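# A Pixton formula for degenerating abelian varieties and a graph sum for toric contact cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Molcho and Ranganathan proved that toric contact cycles are tautological. These cycles are zero loci of sections of powers of the universal Jacobian. We prove an explicit tautological formula for the zero locus of any section of any semistable degeneration of principally polarized abelian varieties, in every torus rank. This proves the unit section conjecture of Bae, Feusi, Iribar López and Molcho over $\mathbb C$, and lifts Pixton's formula for $\lambda_g$ to $\overline{\mathcal A}_g$. It also gives a closed stable graph sum for toric contact cycles on $\overline{\mathcal M}_{g,n}$ itself.

## 1. Introduction

We work over $\mathbb C$, with rational Chow groups. Write $Q[m]=m^TQm$ and $\mathbf e(x)=e^{2\pi ix}$.

A *degeneration* consists of:

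- a smooth proper connected Deligne–Mumford stack $S$, with a normal crossings divisor $D$ and complement $U$;
- a semiabelian scheme $G\to S$ of relative dimension $g$, with zero section $e$, such that $A=G|_U$ is a principally polarized abelian scheme;
- a section $s\in A(U)$.

Degenerations pull back along maps $f:(S',D')\to(S,D)$ with $f^{-1}D\subset D'$. Taking the closure in $G$, define the *zero class*
$$Z(s)=e^*\big[\overline{s(U)}\big]\in \mathrm{CH}^g(S).$$
It commutes with pushforward along modifications of $S$.

For example, let $a_1,\dots,a_n,k\in\mathbb Z^r$ satisfy $\sum a_i=k(2g-2+n)$. Take $S=\overline{\mathcal M}_{g,n}$, let $G$ be the $r$-th power of the multidegree zero Jacobian, and let $s=\mathcal O(\sum a_ip_i)\otimes\omega_{\log}^{-k}$. Put
$$\mathsf{TC}_g(a)=Z(s)\in\mathrm{CH}^{rg}(\overline{\mathcal M}_{g,n}).$$
For $k=0$ this is the toric contact cycle of [MR]. Indeed, that cycle is the Gysin pullback along $e$ of a space which is proper over $G$ by [MW] and birational onto $\overline{s(U)}$.

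### 1.1 Previous results

**Jacobians.** For $r=1$, Faber and Pandharipande [FP] proved that the cycle is tautological, and Pixton's formula for it was proved in [JPPZ, BHPSS]. For all $r$, the cycle is tautological by [MR, Theorem A] and independently by [HS].

The best known formula for $r>1$ is due to Holmes, Molcho, Pandharipande, Pixton and Schmitt [HMPPS]. It computes each of the $r$ factors on a blowup determined by a stability condition. One then multiplies and pushes forward. Maulik and Ranganathan [MaR] extend the tautological property in a different direction, to other Gromov–Witten targets.

**General abelian varieties.** For an abelian scheme, $[e]=\Theta^g/g!$ follows from [DM]. In torus rank at most one, Grushevsky and Zakharov [GZ] proposed a formula. It was proved in 2026 by Bae, Feusi, Iribar López and Molcho [BFIM], extending [BMP].

In arbitrary torus rank, [BFIM, Conjecture 2] predicts that the closure of the unit section is a polynomial in the theta divisor and strict piecewise polynomial classes. The problem of lifting Pixton's formula for $\lambda_g$ to $\overline{\mathcal A}_g$ is raised in [CMOP].

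### 1.2 New results

Near a point of $S$, let $D_j=\{t_j=0\}$ be the branches of $D$. The monodromy of the period matrix around $D_j$ is a positive semidefinite integral matrix $Q_j$. The monodromy of a logarithm of $s$ is a vector $x_j=Q_j\xi_j\in\mathbb Z^g$, with $\xi_j\in\mathbb Q^g$ (see §2.1).

On the cone $\{\ell_j\ge0\}$ put $Q=\sum\ell_jQ_j$ and $x=\sum \ell_jx_j$. For $N\geq 1$, $w\in\mathbb Z^g$ and $y\in\operatorname{im}Q$, define
$$
\begin{aligned}
\vartheta(y)&=\min_{m\in\mathbb Z^g}\big(\tfrac12Q[m]+m\cdot y\big),\\
\mu_{N,w}&=\max_{y\in \operatorname{im}Q}\big((N-1)\vartheta(y)+\vartheta(y+x)-w\cdot y\big),\\
\Phi_{N,w}&=N\mu_{N,w}-\tfrac12Q[w]-w\cdot x-(N-1)\vartheta(x).
\end{aligned}
$$
We show in §2 that the $\Phi_{N,w}$, for $w\in(\mathbb Z/N)^g$, form an intrinsic multiset of piecewise linear functions of $\ell$.

Call $S$ *fine for $N$* if, on every cone, $\vartheta(x)$ is linear and the $\Phi_{N,w}$ are linear and totally ordered. This holds after a log modification and is preserved by pullback. Listed in decreasing order, the $\Phi_{N,w}$ then define $N^g$ boundary $\mathbb Q$-divisors.

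Let $\mathcal B$ be the unique line bundle on $G$, rigidified along $e$, that extends the restriction of the Poincaré bundle to the diagonal. Choose $n>0$ such that $ns$ extends to $G$ in codimension one. Define the Néron–Tate class $\widehat{\mathsf T}$ and its correction $\mathsf T$ by
$$\widehat{\mathsf T}=\frac{c_1((ns)^*\mathcal B)}{2n^2},\qquad \mathsf T=\widehat{\mathsf T}-\sum_j\tfrac12\min_{m\in\mathbb Z^g}Q_j[\xi_j+m]\cdot D_j .$$
On a model fine for $N$, put
$$P_N=N^{-g}\sum_{w\in(\mathbb Z/N)^g}\exp(\mathsf T+\Phi_{N,w}),$$
and let $P_N^d$ be its codimension $d$ part. It commutes with pullback (Lemma 6), so it defines a class in $\mathrm{logCH}(S)$.

**Theorem 1.** *For every degeneration:*

*(a) $N^{g-d}P^d_N$ is a polynomial in $N\ge1$ of degree at most $g+d$. In particular, for $d>g$, $P_N^d$ is a polynomial with constant term zero.*

*(b) On any model fine for $N=1,\dots,2g+1$,*
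$$\boxed{\,Z(s)=P^g_N\big|_{N=0}\,}$$

Part (a) extends the relation $\Theta^{g+1}=0$. It is the analogue of the double ramification relations of [CJ].

**Corollary 2.** *(a) On every degeneration, $Z(s)$ lies in the subring of $\mathrm{CH}(S)$ generated by $\widehat{\mathsf T}$ and strict piecewise polynomials.*

*(b) Conjecture 2 of [BFIM] holds over $\mathbb C$. That is, on every smooth toroidal partial compactification of the universal abelian variety, the class of the closure of the unit section lies in the subring generated by the theta divisor and strict piecewise polynomials.*

*(c) Let $\widetilde Q$ be the convex envelope of $\frac12Q[\cdot]$ restricted to $\mathbb Z^g$. In $\mathrm{logCH}^g(\overline{\mathcal A}_g)$,*
$$(-1)^g\lambda_g=\frac{N^{g}}{g!}\sum_{w\in(\mathbb Z/N)^g}\Big(\widetilde Q(w/N)-\tfrac12Q[w/N]\Big)^g\ \bigg|_{N=0}.$$

For curves we can carry out the pushforward in closed form. Let $\Gamma$ be a stable graph with oriented edge set $E$, boundary operator $\partial$ and gluing map $\iota_\Gamma$. Its multidegree at a vertex $p$ of genus $g_p$ and valence $n_p$ is
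$$\delta(p)=\sum_{i\text{ at }p}a_i-k(2g_p-2+n_p).$$
A *weighting* is an element $w\in((\mathbb Z/N)^r)^E$ with $\partial w=\delta$.

For $N\ge2$ and $v\in\mathbb Z$, let $\bar v\in\{0,\dots,N-2\}$ be the residue of $v$ modulo $N-1$, and put
$$c_N(v)=\frac{v^2+N\bar v(N-1-\bar v)}{2(N-1)}.$$
For $0\le v<N$ this is Pixton's weight $v(N-v)/2$. Extend $c_N$ to $\mathbb Z^r$ by summing over coordinates. Define a polyhedron, and a function on $\mathbb R^E_{\ge 0}$, by
$$\Delta_w=\operatorname{conv}\big\{(c_N(v_e))_{e\in E}:\ v\in(\mathbb Z^r)^E,\ v\equiv w \bmod N,\ \partial v=(1-N)\delta\big\}+\mathbb R^E_{\ge0},$$
$$\chi_w(u)=\sum_{I\subset E}(-1)^{|I|}\,\mathbf 1\big[\mathrm{pr}_I(u)\in \mathrm{pr}_I(\Delta_w)\big].$$
Here $\mathrm{pr}_I$ is the coordinate projection. The function $\chi_w$ has compact support. Finally, put $\eta=\frac12\big(\sum|a_i|^2\psi_i-|k|^2\kappa_1\big)$.

**Theorem 3.** *The codimension $rg$ part of*
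$$e^{\eta}\sum_{\Gamma,w}\frac{N^{-r\,h^1(\Gamma)}}{|\operatorname{Aut}\Gamma|}\ \iota_{\Gamma*}\int_{\mathbb R_{\ge0}^E}\chi_w(u)\exp\Big(-\sum_{e\in E}u_e(\psi_e'+\psi_e'')\Big)\,du$$
*is a polynomial in $N\ge2$ of degree at most $2rg$. Its constant term is $\mathsf{TC}_g(a)$.*

Either Corollary 2(a) or Theorem 3 implies [MR, Theorem A]. Our proof uses no Gromov–Witten theory and no earlier formula for double ramification cycles.

### 1.3 Method

Let $\Theta$ be a theta divisor and $\Theta_s=\Theta-s$. On a flat compactification of $A$ we study
$$\mathcal V_N=R\pi_*\mathcal O\big((N-1)\overline\Theta+\overline\Theta_s\big).$$
Its Chern character is polynomial in $N$. For $N\ge1$ we compute it from a basis of theta functions. For $N=0$ the complex is supported where $s$ vanishes.

Several ingredients are borrowed.

- Riemann–Roch for powers of a theta bundle is used in [FC, vdG].
- The case $N=0$ is a form of the Fourier transform description of the zero section [DM, BMP].
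- The degenerate theta bases come from [Mu, Na, AN].
- The correction $\widehat{\mathsf T}-\mathsf T$ is a tropical theta function; see [BBHJ].
- We also adapt Demazure's computation of toric cohomology and the description of Chern classes of toric vector bundles in [Pa].

## 2. Local structure

### 2.1 Charts

A *chart* at a point of $S$ consists of a multivalued logarithm $\zeta$ of $s$ and a symplectic basis of $H_1$ of a nearby smooth fibre. We require the span of the first $g$ basis vectors to contain the vanishing cycles.

We use the standard description of semistable degenerations [FC, Na]. The first $g$ vectors extend to a frame of $\operatorname{Lie}G$. In this frame $A=\mathbb C^g/(\mathbb Z^g+\tau\mathbb Z^g)$, where
$$\tau=\tau_0+\sum_jQ_j\frac{\log t_j}{2\pi i}$$
and $\tau_0$ is holomorphic. Thus $\omega=dz_1\wedge\dots\wedge dz_g$ generates the determinant of the Hodge bundle. Charts pull back to charts.

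**Lemma 4.** *We have $\zeta=\zeta_0+\sum_j x_j\log t_j/2\pi i$, with $\zeta_0$ holomorphic and $x_j\in\mathbb Z^g\cap Q_j\mathbb Q^g$.*

*Proof.* At the generic point of $D_j$, the scheme $G$ is the identity component of the Néron model. So some multiple $ns$ extends there, and $n\zeta-\tau b$ is holomorphic near a general point of $D_j$ for some $b\in\mathbb Z^g$.

The monodromy of $\zeta$ around $D_j$ is therefore $x_j=Q_jb/n$. This is a real period, so it is integral. The function $\zeta_0$ is then single valued and holomorphic outside codimension two, hence holomorphic. ∎

The monodromies are intrinsic tensors on the lattice of vanishing cycles. So a change of chart changes $(Q,x)$ only by $GL_g(\mathbb Z)$ and by $x\mapsto x+Qb$. For $b\in\mathbb Z^g$ we have
$$\vartheta(y+Qb)=\vartheta(y)-b\cdot y-\tfrac12Q[b].\tag{1}$$
Substituting (1) gives $\Phi_{N,w+Nb}=\Phi_{N,w}$. It also shows that $x\mapsto x+Qb$ turns $\Phi_{N,w}$ into $\Phi_{N,w+b}$, and changes $\vartheta(x)$ by a linear function of $\ell$. Hence the multiset $\{\Phi_{N,w}\}$ is intrinsic.

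**Lemma 5.** *On the closed cone, each of $\vartheta(x)$ and $\mu_{N,w}$ is the minimum of finitely many rational linear functions of $\ell$.*

*Proof.* Write each $Q_j$ as a nonnegative combination of squares of rational linear forms. The kernels of these forms, together with the coordinate hyperplanes, cut $\mathbb R^g$ into pointed cones. Let $\mathcal H=-\mathcal H$ be the union of their Hilbert bases. Every lattice vector is then a sum $\sum n_hh$, with $n_h\in\mathbb N$ and $h^TQh'\ge0$ for all $h,h'$ that occur.

Call $m$ *optimal for $y$* if it attains $\vartheta(y)$. By the decomposition above, this is equivalent to
$$\tfrac12Q[h]+h\cdot(y+Qm)\ge0\quad\text{for all }h\in\mathcal H.\tag{2}$$
These are finitely many linear inequalities in $(\ell,y)$.

Since $x_j\in\operatorname{im}Q_j$, there is a constant $c$ with $|h\cdot x_j|\le c\,Q_j[h]$ for all $h$ and $j$. Suppose $m$ is optimal for $y$, and $m'$ is optimal for $y$ or for $y+x$. Write $m-m'=\sum n_hh$. Adding (2) for $(m,-h)$ and for $(m',h)$ gives
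$$n_hQ[h]\le(1+c)Q[h].$$
So $m-m'$ is bounded modulo $\ker Q$, uniformly in $\ell$. Only finitely many kernels occur, and they are rational. Taking $y=0$ and $m=0$ proves the claim for $\vartheta(x)$.

The maximum defining $\mu_{N,w}$ is attained, because the function decreases quadratically on $\operatorname{im}Q$. At a maximizer $y$ we have
$$w\equiv(N-1)\bar m+\bar m' \pmod{\ker Q},$$
where $\bar m$ and $\bar m'$ are convex combinations of optimal vectors for $y$ and $y+x$ respectively. By the bound above, optimal vectors for $y$ and $y+x$ can be chosen in a finite set independent of $\ell$.

By (2), the region under the graph of $\mu_{N,w}$ is therefore a finite union of projections of rational polyhedral cones. It is convex because $\vartheta$ is jointly concave in $(\ell,y)$. Hence it is a rational polyhedral cone. ∎

### 2.2 Theta divisors

After a finite étale cover of $U$, the group $A[2]$ is constant and $A$ has a symmetric theta divisor $\Theta$. The matrices $Q_j$ are then even. Translate the coordinate $z$ by a half period so that $\Theta$ is the zero locus of
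$$\theta(z)=\sum_{m\in\mathbb Z^g}\mathbf e(\tfrac12\tau[m]+m\cdot z).$$
Then $\Theta_s$ is the zero locus of $\theta(z+\zeta)$. Over $U$, the line bundle $s^*\mathcal B=\pi_*\mathcal O(\Theta_s+\Theta_{-s}-2\Theta)$ has the local frame
$$\beta(\zeta)=\frac{\theta(z)^2}{\theta(z+\zeta)\theta(z-\zeta)},\qquad \beta(\zeta+a+\tau b)=\mathbf e(\tau[b]+2b\cdot\zeta)\,\beta(\zeta).$$
For a function $f$ on the cone, write $t^f=\prod t_j^{f_j}$, where $f_j$ is the value of $f$ on the $j$-th basis vector.

**Lemma 6.** *(a) Let $\sigma$ be a section of $A$ whose coordinate $z$ has monodromies $y_j$, and put $y=\sum\ell_jy_j$. Then $t^{-\vartheta(y)}\theta(z+v)$, for $v\in\operatorname{Lie}G$, is an equation for the closure of $\Theta-\sigma$ in $G$.*

*(b) The class $2\mathsf T$ is the first Chern class of the extension of $s^*\mathcal B$ generated in charts by $t^{2\vartheta(x)}\beta$. In particular, $\mathsf T$ commutes with pullback if $\vartheta(x)$ is linear on cones.*

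*Proof.* (a) Every term of the series is holomorphic, so it converges across $D$ by the maximum principle. At a general point of each $D_j$, some Fourier coefficient in $v$ is a unit. So the zero divisor has no component over $D$.

(b) It suffices to work at a general point of $D_j$, after a ramified base change. If $\zeta$ is holomorphic, the theta functions in $\beta$ all have the same $y$. Then $\beta$ generates $s^*\mathcal B$ by (a).

In general, choose $n$ with $b=n\xi_j$ integral, so that $n\zeta-\tau b$ is holomorphic. The isomorphism $[n]^*\mathcal B=\mathcal B^{n^2}$ identifies $\beta(n\zeta)$ with $\beta(\zeta)^{n^2}$, because they have the same factors of automorphy and agree at $\zeta=0$. So $(ns)^*\mathcal B$ is generated by
$$\beta(n\zeta-\tau b)=\text{unit}\cdot\big(t_j^{-Q_j[\xi_j]}\beta(\zeta)\big)^{n^2}.$$
On this ray $2\vartheta(x)=\min_mQ_j[\xi_j+m]-Q_j[\xi_j]$, and (b) follows. ∎

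### 2.3 Theta frames

Let $N\ge1$. Locally on $U$, the bundle $\pi_*\mathcal O((N-1)\Theta+\Theta_s)$ has the classical frame
$$F_w=\frac{\sum_{m\equiv w\bmod N}\mathbf e\big(\frac1{2N}\tau[m]+m\cdot(z+\zeta/N)\big)}{\theta(z)^{N-1}\,\theta(z+\zeta)},\qquad w\in(\mathbb Z/N)^g.$$
We call it a *theta frame*. It depends on the symplectic basis and on the lifts $z$ and $\zeta$.

**Lemma 7.** *There is a finite group $\mathcal G$ of constant matrices such that any two theta frames satisfy $F'=cRF$, with $R\in\mathcal G$ and*
$$c^{4N}=(\beta'/\beta)^{2(N-1)}(\omega'/\omega)^{2N(N-1)}.$$

*Proof.* The group $Sp_{2g}(\mathbb Z)$ is generated by $\tau\mapsto-\tau^{-1}$ and by $\tau\mapsto\tau+\Sigma$ with $\Sigma$ symmetric integral. No nonzero translation preserves $\Theta$. So every change of frame is a composite of the following.

1. Adding a period to $z$ changes nothing.
2. The change $\zeta\mapsto\zeta+a$ multiplies $F_w$ by $\mathbf e(w\cdot a/N)$. It fixes $\beta$ and $\omega$.
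3. The change $\zeta\mapsto\zeta+\tau b$ fixes $\omega$ and gives
$$F'_w=\mathbf e\big(\tfrac{N-1}{2N}(\tau[b]+2b\cdot\zeta)\big)F_{w+b}.$$
4. The change $(\tau,z)\mapsto(\tau+\Sigma,\ z+\frac12\operatorname{diag}\Sigma)$ multiplies $F_w$ by $\mathbf e\big(\frac{N+1}{2N}\Sigma[w]\big)$. It fixes $\beta$ and $\omega$.
5. For $(\tau,z,\zeta)\mapsto(-\tau^{-1},\tau^{-1}z,\tau^{-1}\zeta)$, we have $\omega'=\omega/\det\tau$. Poisson summation gives $\beta'=\mathbf e(-\tau^{-1}[\zeta])\beta$ and
$$F'_w=\det(\tau/i)^{\frac{1-N}2}\,\mathbf e\big(-\tfrac{N-1}{2N}\tau^{-1}[\zeta]\big)\cdot N^{-g/2}\sum_v\mathbf e(-v\cdot w/N)F_v.$$

The identity for $c$ holds in each case. Let $\mathcal G$ be generated by the constant matrices that occur.

These matrices normalize the finite Heisenberg group generated by the matrices in cases 2 and 3 and the $2N$-th roots of unity. That group acts irreducibly, so $\mathcal G$ is finite modulo scalars by Schur's lemma. All determinants in $\mathcal G$ are $4N$-th roots of unity, so $\mathcal G$ is finite. ∎

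From now on, put
$$\alpha_w=\mu_{N,w}-\frac{\frac12Q[w]+w\cdot x}{N}=\frac{\Phi_{N,w}+(N-1)\vartheta(x)}N.\tag{3}$$

## 3. Cohomology over a disc

Consider a chart over a small disc $\mathbb D$, with coordinate $t$ and $Q$ even. After a change of basis, $Q$ is positive definite on $\Lambda=\mathbb Z^{g'}$ and zero on $\mathbb Z^{g-g'}$. Write $z=(z',z'')$ accordingly, and $\mathsf z^m=\mathbf e(m\cdot z')$.

Dividing $\mathbb D\times\mathbb C^g$ by the single-valued periods gives a torus torsor $\widetilde G$ over an abelian family $B\to\mathbb D$. For $t\ne0$ we have $A_t=\widetilde G_t/\Lambda$.

Choose a $Q\Lambda$-periodic rational polytopal decomposition $\mathcal P$ of $\mathbb R^{g'}$. We require that $\vartheta(y)$ and $\vartheta(y+x)$ be affine on cells, and that no cell meet a nontrivial translate of itself. A base change $t\mapsto t^n$ multiplies $Q$, $x$ and $\mathcal P$ by $n$. So we may assume that all vertices are integral.

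We recall Mumford's construction [Mu, Na]. Each cell $\sigma$ gives a toric chart
$$\operatorname{Spec}\mathbb C[t^a\mathsf z^m:\ a+m\cdot y\ge0\text{ on }\sigma].$$
Glue these charts and form the bundle $\widetilde X\to B$ associated with $\widetilde G$. The group $\Lambda$ acts freely and properly discontinuously on $\widetilde X$. The quotient $X\to\mathbb D$ is proper and flat, with toric singularities. Its central fibre $X_0$ is a proper scheme, covered by the central fibres $U_\sigma$ of the charts. Each $U_\sigma$ is affine over $B_0$.

Over a cell where $\vartheta(y)=a+m\cdot y$, the function $\theta(z)/t^a\mathsf z^m$ is holomorphic. These functions define a Cartier divisor $\overline\Theta$ on $X$. Define $\overline\Theta_s$ in the same way from $\theta(z+\zeta)$ and $\vartheta(y+x)$. Put $M=\mathcal O((N-1)\overline\Theta+\overline\Theta_s)$.

**Proposition 8.** *(a) If $N\ge1$, then $H^i(X_0,M)=0$ for $i>0$, and the sections $t^{\alpha_w}F_w$ form a frame of $\pi_*M$.*

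*(b) If $N=0$, then $H^*(X_0,M)=0$ unless $s$ extends to $G$ with $s(0)=0$.*

*Proof.* For $m\in\Lambda$ put
$$\phi_m(y)=(N-1)\vartheta(y)+\vartheta(y+x)-m\cdot y,\qquad a_\sigma(m)=\max_\sigma\phi_m\in\mathbb Z.$$
Multiply sections of $M$ by $\theta(z)^{N-1}\theta(z+\zeta)$ and decompose them into torus weights. A monomial $t^a\mathsf z^m$ is allowed over $\sigma$ exactly when $a\ge a_\sigma(m)$. Therefore
$$H^q(U_\sigma,M)=\bigoplus_{m\in\Lambda}t^{a_\sigma(m)}\mathsf z^m\otimes H^q(B_0,M_m).$$
Here $M_m$ is a line bundle algebraically equivalent to $N$ times the principal polarization of $B_0$. On the $m$-th summand, restriction to a face $\sigma'$ is the identity if $a_{\sigma'}(m)=a_\sigma(m)$, and is zero otherwise.

Consider the ordered Čech spectral sequence of the finite cover of $X_0$ by the $U_\sigma$. Its terms are indexed by $\Lambda$-orbits of tuples of intersecting cells. The differential $d_1$ preserves the $\Lambda$-orbit of the label $(m,a)$, where $\Lambda$ acts on labels by translating the function $\phi_m-a$.

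Fix $(m,a)$, with stabilizer $\Lambda'$. Let $K_a$ be the nerve of the cover of $\{\phi_m\ge a\}$ by its intersections with the cells. These intersections are convex polytopes, so $K_a\simeq\{\phi_m\ge a\}$.

The tuples whose intersection $\sigma$ has $a_\sigma(m)=a$ are the simplices of $K_a$ not in $K_{a+1}$. In each case below there are finitely many of them modulo $\Lambda'$, in each degree. The corresponding summand of $E_1^{\bullet,q}$ is thus
$$\operatorname{Hom}_{\Lambda'}\big(C_\bullet(K_a,K_{a+1}),\ H^q(B_0,M_m)\big).\tag{4}$$

*Case $N\ge1$.* The group $\Lambda'$ is trivial. The function $\phi_m$ is concave and tends to $-\infty$, so $K_a$ is finite and is empty or contractible. Also $M_m$ is ample.

Hence (4) has cohomology only in Čech degree zero with $q=0$. This proves the vanishing. It follows that $\pi_*M$ is free of rank $N^g$ and commutes with base change.

By (3) and the periodicity of $\alpha_w$, the numerator of $t^{\alpha_w}F_w$ is
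$$\sum_{m\in\Lambda,\ m\equiv w'\bmod N}t^{\max\phi_m}\,\mathsf z^m f_{m,w''}(t,z'').$$
At $t=0$ the $f_{m,w''}$ are, up to nonzero constants, the classical theta basis of $H^0(B_0,M_m)$. So $t^{\alpha_w}F_w$ is a regular section.

Different classes $w'$ involve disjoint sets of weights. For fixed $w'$, look at the weight $w'$ component over a cell where $\phi_{w'}$ is maximal. This shows that the $N^g$ sections are linearly independent on $X_0$, which proves (a).

*Case $N=0$ and $x_m:=x+Qm\ne0$.* By (1),
$$\phi_m(y)=\vartheta(y+x_m)-\vartheta(y)+\text{const}=-x_m^TQ^{-1}y+O(1).$$
The stabilizer is $\Lambda'=\Lambda\cap x_m^\perp$. It acts cocompactly on each region where $\phi_m$ lies in a compact interval.

Since $\vartheta$ is concave, $\phi_m$ is nonincreasing in the direction $x_m$. The set $\{\phi_m\ge a\}$ contains a half-space $\{x_m^TQ^{-1}y\le c\}$, and it deformation retracts onto that half-space along $-x_m$. So every $K_a$ is contractible.

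Hence $C_\bullet(K_a,K_{a+1})$ is an acyclic complex of free $\mathbb Z[\Lambda']$-modules in nonnegative degrees. Such a complex is contractible, so (4) is acyclic.

*Case $N=0$ and $x_m=0$.* Change $\zeta$ by a period so that $x=0$ and $m=0$. Then $\zeta$ is holomorphic and $s$ extends to $G$. We have $\phi_0=0$, so only $a=0$ contributes, and (4) computes
$$H^*\big(\Lambda,H^q(B_0,M_0)\big).$$
The bundle $M_0\in\operatorname{Pic}^0B_0$ corresponds to $\zeta''(0)$. It has no cohomology unless it is trivial.

If it is trivial, change $\zeta$ by a period so that $\zeta''(0)=0$. Translations act trivially on $H^q(B_0,\mathcal O)$, so $\Lambda$ acts through the character $\lambda\mapsto\mathbf e(\pm\lambda\cdot\zeta'(0))$. A nontrivial character of a lattice has no cohomology. If the character is trivial, then $\zeta'(0)$ is integral and $s(0)=0$. This proves (b). ∎

## 4. The global computation

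Put $C^d(N)=N^{g-d}P_N^d$.

**Proposition 9.** *For every degeneration, $C^d(N)$ is a polynomial in $N\ge1$ of degree at most $g+d$. The class $C^d(0)$ vanishes over the complement of $e^{-1}\big(\overline{s(U)}\big)$.*

*Proof.* Fix any finite set of positive values of $N$ that contains $1,\dots,g+d+1$. It suffices to prove the statements for this set. We may assume that $S$ is fine for all of these values.

Pullback along an alteration is injective on rational Chow groups, also over open subsets. So we may assume that $S$ is a projective variety, that $A[2]$ is constant, and that $\Theta$ exists. By Kawamata's covering lemma we may also assume that all $\mu_{N,w}$ are integral.

**Step 1: a flat family.** Choose a smooth projective compactification $\overline A\to S$ of $A$, with normal crossings boundary $\{\prod u_j=0\}$.

Apply Lemmas 4 and 5 over $\overline A$ to the translates of the tautological section by $A[2]$ and by $s+A[2]$. Let $y$ be the monodromy of the coordinate $z$. After modifying $\overline A$, both $\vartheta(y)$ and $\vartheta(y+x)$ are linear on its cones. The local equations
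$$u^{-\vartheta(y)}\theta(z),\qquad u^{-\vartheta(y+x)}\theta(z+\zeta)\tag{5}$$
define divisors $\overline\Theta$ and $\overline\Theta_s$ on $\overline A$. They are independent of the chart by Lemma 6(a). By linearity, their pullbacks are again given by (5).

Weak semistable reduction [AK] gives an alteration of $S$ and a modification $Y$ of the main component of the pullback of $\overline A$. The map $\pi:Y\to S$ is projective, toroidal and flat, with reduced fibres. Its base change to any smooth curve not contained in the toroidal boundary is again toroidal [AK, §6], and so has rational singularities.

Enlarge $D$ to contain that boundary and the locus where $Y_b\to A_b$ is not birational. Blow up $S$ to restore normal crossings, and pull back $Y$. Put
$$\mathcal V_N=R\pi_*\mathcal O_Y((N-1)\overline\Theta+\overline\Theta_s).$$
This is a perfect complex, and it commutes with base change.

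Let $L=\mathcal O_Y(\overline\Theta)$. In K-theory, $L^N=\sum_i\binom Ni(L-1)^i$. Each factor $L-1$ lowers the dimension of support by one. Hence $\operatorname{ch}_d\mathcal V_N$ is a polynomial in $N\ge0$ of degree at most $g+d$.

**Step 2: restriction to curves.** Let $\mathbb D\to S$ be a germ of an algebraic curve not contained in $D$, ramified enough for §3 to apply. Choose a resolution $Y'\to Y_{\mathbb D}$ with normal crossings central fibre.

Near each point of that fibre, $t$ and the $\mathsf z^m$ are Laurent monomials times units, and $z''$ is holomorphic, by Lemma 4. After a toroidal modification, every cone of $Y'$ maps into the cone over a cell of $\mathcal P$. We then obtain a proper bimeromorphic morphism $Y'\to X$.

By (5), the line bundles on $Y_{\mathbb D}$ and on $X$ have the same pullback to $Y'$. Both spaces have rational singularities. So the derived restriction of $\mathcal V_N$ to $\mathbb D$ is $R\pi_*M$.

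Every point of $S$ lies on such a curve. By Proposition 8(b), $\mathcal V_0$ is acyclic outside $e^{-1}(\overline{s(U)})$. By Proposition 8(a), $\mathcal V_N$ is a vector bundle for $N\ge1$.

We claim that the $t^{\alpha_w}F_w$ form a frame of $\mathcal V_N$ in every chart. Compare them with any local frame. The comparison matrix and its inverse are holomorphic off $D$. By Proposition 8(a), they are bounded on each coordinate disc transverse to the smooth part of $D$. So their negative Laurent coefficients vanish. They extend in codimension one, and hence everywhere.

**Step 3: Chern roots.** Fix $N\ge1$ in our finite set. By Lemma 7, the projectivized theta frames define a flat structure on $\mathbb P(\mathcal V_N|_U)$ with finite monodromy. After a further alteration it is trivial, so
$$\mathcal V_N|_U=W\otimes\mathcal N,$$
where $W=\mathbb C^{N^g}$ and $\mathcal N$ is a holomorphic line bundle.

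Each theta frame has the form $F_w=b_w\otimes\mathbf n$, where $(b_w)$ is a $\mathcal G$-translate of the standard basis. Put $o=|\mathcal G|$. By Lemma 7, the rule
$$\mathbf n^{4No}\longmapsto\beta^{2(N-1)o}\,\omega^{2N(N-1)o}\tag{6}$$
is a well-defined isomorphism of line bundles on $U$.

Choose a full flag $W_\bullet$ in general position with respect to these finitely many bases. In a chart, order the basis so that $\alpha_1\ge\alpha_2\ge\cdots$. The differences $\alpha_i-\alpha_j$ are integral, because all the $t^{\alpha_i}\mathbf n$ are single valued.

The flag has an adapted basis $v_i=b_i+\sum_{j>i}c_{ij}b_j$. We have
$$t^{\alpha_i}v_i\otimes\mathbf n=t^{\alpha_i}F_i+\sum_{j>i}c_{ij}\,t^{\alpha_i-\alpha_j}\,t^{\alpha_j}F_j .$$
This is a holomorphic unitriangular change of frame. So $W_\bullet\otimes\mathcal N$ extends to a filtration of $\mathcal V_N$ by subbundles. The $i$-th quotient is the extension of $\mathcal N$ generated by $t^{\alpha_i}\mathbf n$.

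By (3), (6), Lemma 6(b) and GAGA, this quotient has first Chern class
$$\tfrac{N-1}N\mathsf T+\tfrac{N-1}2\lambda_1-\tfrac1N\Phi_{N,i}.$$
Summing the exponentials gives
$$\exp\big(-\mathsf T-\tfrac{N-1}2\lambda_1\big)\operatorname{ch}\mathcal V_N=\sum_w\exp\Big(-\frac{\mathsf T+\Phi_{N,w}}N\Big)=\sum_d(-1)^dC^d(N).\tag{7}$$

By Step 1, the codimension $d$ part of the left side is a polynomial of degree at most $g+d$. By Step 2, its value at $N=0$ vanishes outside $e^{-1}(\overline{s(U)})$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Part (a) is contained in Proposition 9. We prove (b) together with
$$C^d(0)=0\quad\text{for }d<g.\tag{8}$$

Pushforward along an alteration multiplies both sides of (b) by its degree. So we may assume that $S$ is a projective variety. We may also assume that it is fine for $N\le2g+1$, both for $s$ and for the zero section.

Choose a smooth compactification $G\subset\overline G$ over $S$ such that $\overline G\setminus A$ has normal crossings. Consider the degeneration over $\overline G$ given by the pullback of $G$ and the tautological section.

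Over the open set $G$ that section extends, so we can take $x=0$, and the model is already fine there. By subdividing only the other cones, we make $\overline G$ fine.

Since $\overline G$ is separated, the closure of the tautological section meets the zero section exactly over $e(S)\subset\overline G$. This locus is irreducible of codimension $g$. Proposition 9 and excision give (8) on $\overline G$, and
$$C^g(0)=c\,[e(S)]\quad\text{for some }c\in\mathbb Q.$$
Restrict to a fibre $A_u$ with $u\in U$. There $C^g(N)=\Theta^g/g!$, which has degree one. Hence $c=1$.

Finally, choose a normal crossings modification $S'\to S$ on which $s$ extends to a map $\bar s:S'\to\overline G$. The closure of $s(U)$ in $G\times_SS'$ is the graph of $\bar s$ over $\bar s^{-1}(G)$. So on $S'$,
$$Z(s)=\bar s^*[e(S)]=C^g(0),$$
and (8) also pulls back to $S'$. Pushing forward to $S$ finishes the proof. ∎

*Proof of Corollary 2.* (a) Let $\nu:S'\to S$ be a log modification that is fine for $N\le 2g+1$. The class $\mathsf T$ on $S'$ differs from $\nu^*\widehat{\mathsf T}$ by a boundary divisor. Piecewise polynomial classes push forward along $\nu$ to strict piecewise polynomial classes [MPS]. Now apply Theorem 1 and the projection formula.

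(b) First let $S$ be a complete toroidal compactification of the universal abelian variety, and let $s$ be the tautological section. Choose a smooth subdivision $S'$ in which $\{x=0\}$ is a union of cones.

Then $S'$ contains, as an open substack, the universal semiabelian scheme over a toroidal compactification of $\mathcal A_g$. As in the preceding proof, $Z(s)$ on $S'$ is the class of its zero section. Pushing forward gives $Z(s)=[\bar e]$ on $S$, and (a) applies. Any two extensions of the theta class differ by a boundary divisor, so the choice of extension is irrelevant.

A partial compactification has a log modification that is open in a complete one. Restrict to that open set and push forward.

(c) Take $s=0$. Then $Z(s)=c_g(\operatorname{Lie}G)=(-1)^g\lambda_g$ and $\mathsf T=0$. Convex duality gives $\mu_{N,w}=N\widetilde Q(w/N)$. ∎

## 6. Proof of Theorem 3

We apply Theorem 1 in relative dimension $rg$. Fix a stable graph $\Gamma$ and put
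$$H=H_1(\Gamma,\mathbb Z^r),\qquad\langle f,f'\rangle=\sum_e\ell_e\,f_e\cdot f_e'.$$
A *flow* is an element $f\in(\mathbb Z^r)^E$ with $\partial f=\delta$. Choose one flow $f_0$.

By the Picard–Lefschetz formula, $Q$ and $x$ factor through a surjection $\mathbb Z^{rg}\to H$. On $H$ they are $Q[m]=\|m\|^2$ and $m\cdot x=\langle m,f_0\rangle$. Put
$$\mathsf m=\min_{f\text{ flow}}\tfrac12\|f\|^2=\vartheta(x)+\tfrac12\|f_0\|^2.$$

**The class $\mathsf T$.** On the multidegree zero Jacobian, $\mathcal B$ is the inverse of the Deligne self-pairing [MB]. For the line bundles $L_1,\dots,L_r$ defining $s$ we have $-\frac12\sum\pi_*c_1(L_i)^2=\eta$.

At the generic point of a boundary divisor, we correct the multidegree to zero by a vertical $\mathbb Q$-divisor. This subtracts $\frac12\|f_{\mathbb R}\|^2$ times that boundary divisor, where $f_{\mathbb R}$ is the real flow orthogonal to $H$. Passing from $\widehat{\mathsf T}$ to $\mathsf T$ subtracts a further $\frac12\min_f\|f-f_{\mathbb R}\|^2$. By Pythagoras,
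$$\mathsf T=\eta-\mathsf m.\tag{9}$$

**The functions $\Phi$.** Let $q$ be the piecewise linear interpolation of $v^2/2$ at the integers, summed over the $r$ coordinates. Put $\widetilde Q(u)=\sum\ell_eq(u_e)$.

Incidence matrices of graphs are totally unimodular. So $H_{\mathbb R}$ meets each integral unit box in a lattice polytope, and
$$\vartheta(y)=\min_{u\in H_{\mathbb R}}\big(\widetilde Q(u)+u\cdot y\big).$$
For $N\ge 2$ and $w\in H$, linear programming duality gives
$$\mu_{N,w}=\min_{u\in H_{\mathbb R}}\Big(\widetilde Q(u)+u\cdot x+(N-1)\widetilde Q\big(\tfrac{w-u}{N-1}\big)\Big).$$
The function being minimized is affine on unit boxes, so the minimum is attained at some $u\in H$.

Put $f=f_0+u$ and $\tilde w=f_0+w$. Direct expansion gives, on each edge,
$$\tfrac N2|f_e|^2+N(N-1)\,q\big(\tfrac{\tilde w_e-f_e}{N-1}\big)-\tfrac12|\tilde w_e|^2=c_N(\tilde w_e-Nf_e).$$
As $f$ runs over flows, $v=\tilde w-Nf$ runs over all $v\equiv\tilde w \bmod N$ with $\partial v=(1-N)\delta$. Hence
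$$\Phi_{N,w}=\Psi_{\tilde w}-(N-1)\mathsf m,\qquad\text{where}\quad\Psi_{\tilde w}(\ell)=\min_{u\in\Delta_{\tilde w}}u\cdot\ell.\tag{10}$$
Each weighting arises from exactly $N^{r(g-h^1(\Gamma))}$ elements of $(\mathbb Z/N)^{rg}$.

By (9) and (10),
$$\frac{\eta+\Psi_{\tilde w}}N=\frac{\mathsf T+\Phi_{N,w}}N+\mathsf m.$$
Multiply $\sum_d C^d(N)$ by $e^{\mathsf m}$. This preserves polynomiality and the degree bound. By (8), it also preserves the codimension $rg$ part at $N=0$.

Let $\nu$ be a sufficiently fine log modification of $\overline{\mathcal M}_{g,n}$. We conclude that $\mathsf{TC}_g(a)$ is the constant term of the codimension $rg$ part of
$$e^\eta\ \nu_*\Big(N^{-r\,h^1(\Gamma)}\sum_{\text{weightings }w}e^{\Psi_w}\Big).\tag{11}$$
The expression in parentheses is a piecewise power series, given here on the cone of $\Gamma$.

**The pushforward.** The pushforward of a piecewise polynomial is computed cone by cone, by equivariant toric pushforward [Br, MPS]. By Dickson's lemma, $\Delta_w$ is a polyhedron. Brion's formula [Br], which in this case is equivalent to Aluffi's formula [Al], gives
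$$\nu_*e^{-\Psi_w}=\prod_{e\in E}\ell_e\cdot\int_{\Delta_w}e^{-u\cdot\ell}\,du .$$

For $J\subset E$, define $\chi^J_w$ on $\mathbb R^J_{\ge0}$ by the sum defining $\chi_w$, restricted to $I\subset J$. If some $u_e$ exceeds all coordinates of all vertices of $\Delta_w$, the terms for $I$ and $I\cup\{e\}$ cancel. So $\chi_w^J$ has compact support.

Möbius inversion gives $\mathbf 1_{\Delta_w}=\sum_J(-1)^{|J|}\chi^J_w\circ\mathrm{pr}_J$. Integrate, and then change the sign in odd degrees. This gives
$$\nu_*e^{\Psi_w}=\sum_{J\subset E}\ \prod_{e\in J}\ell_e\int_{\mathbb R^J_{\ge0}}\chi_w^J(u)\,e^{u\cdot\ell}\,du .$$

A strict piecewise polynomial $(f_\Gamma)$ has the class
$$\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\,\iota_{\Gamma*}f_\Gamma^+\big((-\psi'_e-\psi''_e)_e\big),$$
where $f_\Gamma^+\prod_e\ell_e$ is the sum of the monomials of $f_\Gamma$ that involve every edge [HMPPS, MPS]. In our case only $J=E$ contributes to $f_\Gamma^+$. Substituting into (11) proves Theorem 3. ∎

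## 7. Three checks

These checks are not used in the proofs. Below, $B_2(\xi)$ is the Bernoulli polynomial and $B_{2g}$ is the Bernoulli number.

**Elliptic curves.** Take $g=1$, $Q=\ell$ and $x=\xi\ell$ with $0\le\xi\le\frac12$. For $0\le w<N$,
$$\Phi_{N,w}=\ell\big(\tfrac12w(N-w)-w\xi\big).$$
Theorem 1 gives $Z(s)=\widehat{\mathsf T}-\frac\ell2B_2(\xi)$. This is Tate's formula for the local height.

**Torus rank one.** On this locus, Corollary 2(c) gives $\lambda_g=\frac{B_{2g}}{2^gg!}D^g$, in agreement with [BFIM].

**A rank two contact cycle.** On a blowup of $\overline{\mathcal M}_{1,2}$, the vector $(2,-2)$ gives
$$2\psi_1+2\psi_2-\lambda_1-\min(\ell_1,\ell_2),$$
where the last term lives on the cone of the two-edge cycle. The square of this class has degree $\frac13-\frac12=-\frac16$.

A change of basis in $\mathbb Z^2$ identifies the same toric contact cycle with $-\lambda_1\cdot\mathsf{DR}_1(2,-2)$. That class also has degree $-\frac16$.
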